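\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Stable Lagrangian self-shrinkers of large entropy]
{Hamiltonian F-stable closed Lagrangian self-shrinkers of arbitrarily large entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, for every $n\geq 2$, closed Lagrangian self-shrinkers immersed in $\C^n$ which are strictly Hamiltonian F-stable and have arbitrarily large entropy and first Betti number. They can be taken orientable if $n\geq 4$. Each of them is a local minimum of the entropy under Hamiltonian deformations, and models a singularity of the Lagrangian mean curvature flow which no small Hamiltonian perturbation removes. Moreover every closed Lagrangian self-shrinker is a limit of domains in stable ones.
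\end{abstract}

\maketitle

\section{Introduction}

An immersed submanifold of Euclidean space is a self-shrinker if $H=-\frac12x^\perp$. By Huisken's monotonicity formula \cite{Huisken}, self-shrinkers model the singularities of the mean curvature flow. They are far too numerous to be listed, and Colding and Minicozzi \cite{CM} proposed to classify only those which survive a perturbation. Their tools are the F-functional and the entropy,
$$F_{x_0,t_0}(\Sigma)=(4\pi t_0)^{-\frac n2}\int_\Sigma e^{-\frac{|x-x_0|^2}{4t_0}},\qquad
\lambda(\Sigma)=\sup_{x_0,t_0}F_{x_0,t_0}(\Sigma).$$
Among embedded hypersurfaces they found that only spheres, cylinders and planes survive.

For the Lagrangian mean curvature flow \cite{Smoczyk} it is natural to perturb within a Hamiltonian isotopy class, as in the program of Thomas and Yau \cite{ThomasYau}. Li and Zhang \cite{LiZhang} worked out the second variation in this setting. Put $f=|x|^2/4$ and $\Delta_f=\Delta-\la\nabla f,\nabla\cdot\ra$, and let $\V$ be the space of dimension $(n+1)^2$ spanned by
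\begin{equation}\label{V}
1,\qquad \la x,w\ra\quad(w\in\C^n),\qquad q_A=\la Ax,x\ra-2\operatorname{tr}_{\C}A\quad(A\text{ Hermitian}).
\end{equation}
On every Lagrangian self-shrinker in $\C^n$ these functions solve $-\Delta_fu=\lambda u$ with $\lambda=0,\frac12,1$ respectively. The last two families generate the translations and the unitary rotations. By \cite[Theorem 1.3]{LiZhang}, whose proof does not use an orientation, a closed connected Lagrangian self-shrinker is Hamiltonian F-stable exactly when its eigenfunctions with eigenvalue in $(0,1)$ are linear.

\begin{definition}
A closed Lagrangian self-shrinker is strictly Hamiltonian F-stable if every eigenfunction of $-\Delta_f$ with eigenvalue at most $1$ is the restriction of an element of $\V$.
\end{definition}

The Clifford torus is Hamiltonian F-stable \cite{LiZhang,Yang}, and Li and Zhang asked for further examples. It is not strictly stable. In fact Evans, Lotay and Schulze \cite{ELS} showed that in $\C^2$ arbitrarily small Hamiltonian perturbations lower its entropy and destroy the singularity. They asked which Lagrangian self-shrinkers in $\C^2$ locally minimize the entropy under Hamiltonian variations. The hypersurface case suggests a short list. We show that there is no finite list, and no bound on entropy or topology, in any dimension $n\ge2$.

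\begin{theorem}\label{thm1}
For every $n\geq2$ there are closed connected strictly Hamiltonian F-stable Lagrangian self-shrinkers $L_j$ immersed in $\C^n$ with
$$\lambda(L_j)\to\infty,\qquad b_1(L_j)\to\infty .$$
If $n\geq 4$ they can be taken orientable.
\end{theorem}

Any closed Lagrangian self-shrinker, however unstable, is almost contained in a stable one.

\begin{theorem}\label{thm2}
Let $\Sigma_*$ be a closed connected Lagrangian self-shrinker in $\C^n$, $n\geq2$. The $L_j$ in the first assertion of Theorem \ref{thm1} can be chosen together with open sets $\Omega_j\subset\Sigma_*$ and embeddings $\iota_j:\Omega_j\to L_j$ such that
$$\operatorname{Vol}(\Sigma_*\setminus\Omega_j)\to0,\qquad \|x\circ\iota_j-x\|_{C^1(\Omega_j)}\to0 .$$
If $n\geq4$ and $\Sigma_*$ is orientable, the $L_j$ can be taken orientable.
\end{theorem}

By the principle of linearized stability, strict stability passes to the flow. A Hamiltonian perturbation of a Lagrangian immersion means a nearby Lagrangian immersion with the same Liouville class.

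\begin{theorem}\label{thm3}
Let $L$ be strictly Hamiltonian F-stable and $L'$ a Hamiltonian perturbation sufficiently close to $L$ in $C^\infty$. Then the mean curvature flow $L'_t$ of $L'$ is smooth for $0\le t<1$, and there are $x_0\in\C^n$ and $U\in U(n)$ such that $(1-t)^{-1/2}(L'_t-x_0)$ converges smoothly to $UL$ as $t\to1$. Moreover $\lambda(L')\geq\lambda(L)$, with equality only if $L'=x_0+UL$.
\end{theorem}

Up to scaling, the Hamiltonian perturbations of $L$ are all the nearby monotone Lagrangian immersions. Thus each $L_j$ is the singularity model of an open set of monotone initial data.

We point out what is not obtained. Our examples are immersed, and for $n=2,3$ we do not produce orientable ones. Since $b_1(L_j)$ is large, they are unstable under non-Hamiltonian Lagrangian variations \cite[Theorem 1.1]{LiZhang}, and we do not address the question in \cite{LiZhang} about examples with $b_1=1$.

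F-stability in higher codimension was first studied in \cite{ALW,ArezzoSun,LeeLue}. Chen and Ma \cite{ChenMa} used non-Hamiltonian variations to perturb away toroidal singularities. Recently Braxton, Lee and Zhu \cite{BLZ} proved that the noncompact M\"obius self-shrinker of Lee and Wang is F-stable, and T.-K.~Lee and Y.-I.~Lee \cite{LeeLee} showed that planes are the only oriented Lagrangian self-shrinkers of finite entropy in $\C^2$ which are F-stable under all variations. Colding and Minicozzi \cite{CM2} bounded the entropy of closed generic singularities of surfaces in terms of the genus.

The idea of the proof is as follows. We average the self-shrinkers of Anciaux \cite{Anciaux} over $U(n)$ and over their parameter. On ambient functions, the resulting diffuse object has an explicit spectrum, and it is strictly stable. We approximate it by many rotated self-shrinkers, and join these by so many randomly placed Lawlor necks \cite{Lawlor} that every function of bounded energy is close to an ambient one. The glued manifold then inherits the spectral gap. The same gap inverts the linearized equation, so the pieces need not be nondegenerate.

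Lawlor necks were glued into special Lagrangians by Butscher, Joyce and Y.-I.~Lee \cite{Butscher,Joyce,Lee}, and into translators by Su \cite{Su}. Building manifolds with a spectral gap from graphs goes back to Buser \cite{Buser}. Our random choice is modelled on the theorem of Alon and Roichman \cite{AR}, and the coupling of sheets through many small necks is familiar in homogenization \cite{MK}.

In Section \ref{sec2} we reduce the self-shrinker equation to a scalar equation. Section \ref{sec3} computes the spectrum of the averaged object, and Section \ref{sec4} replaces it by the rotations of finitely many self-shrinkers. The gluing is done in Section \ref{sec5}. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec6}, and Theorem \ref{thm3} in Section \ref{sec7}.

\section{Legendrian lifts and Hamiltonian deformations}\label{sec2}

In this section we lift Lagrangians to a contact manifold and describe their Hamiltonian deformations by potentials.

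Fix $n\geq2$ and $\Sigma_*$ as in Theorem \ref{thm2}. For Theorem \ref{thm1} take the Clifford torus. Let $T=2\pi$ if $n\geq4$ and $\Sigma_*$ is orientable, and $T=\pi$ otherwise. Put $r=|x|$, $\beta=\frac12\la Jx,dx\ra$ and
$$Y=\C^n\times\R/T\Z,\qquad\text{with contact form }d\vartheta-\beta .$$
We identify each contact hyperplane with $\C^n$ and write $\nabla_H$ for the gradient along it. The group $G=U(n)$ acts by $g(x,\vartheta)=(gx,\vartheta+\arg\det g)$. It preserves the contact form and is transitive on each level set of $r$.

The angle of the Lagrangian plane $g\R^n$ is $\theta=\arg\det g\in\R/\pi\Z$, and $H=J\nabla\theta$ on a Lagrangian. A Legendrian immersion $L\to Y$, $p\mapsto\hat p=(x,\vartheta)$, projects to a Lagrangian immersion. We call $E=\theta-\vartheta$ mod $\pi$ its \emph{defect}. It is unchanged by $G$. It will always be small, and we regard it as a real function. From $d\vartheta=\beta$ we get
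\begin{equation}\label{defect}
J\nabla E=H+\tfrac12x^\perp .
\end{equation}
So Legendrians with $E=0$ are self-shrinkers. Conversely every Lagrangian self-shrinker, orientable if $T=2\pi$, has a lift with $E=0$, and we always use such a lift. If $T=2\pi$, then $\vartheta+E$ lifts $\theta$ to $\R/2\pi\Z$, so a Legendrian with small defect is orientable.

If $\phi$ is one of the functions \eqref{V} and $\lambda_\phi=0,\frac12,1$ accordingly, then \eqref{defect} gives
\begin{equation}\label{almosteigen}
\Delta_f\phi+\lambda_\phi\phi=\la J\nabla E,D\phi\ra ,
\end{equation}
where $D$ is the Euclidean gradient. The first variation of $F_{0,1}$ along the rotation field $JAx$ vanishes. Hence for closed $L$
\begin{equation}\label{balance}
\int_L\la\nabla E,\nabla q_A\ra e^{-f}=0 .
\end{equation}

Let $h(v_1,v_2,v_3)=\la D_{v_1}v_2,Jv_3\ra$ be the second fundamental form, and $h_\xi$ the endomorphism given by $h(\xi,\cdot,\cdot)$.

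\begin{lemma}\label{deform}
Let $u$ be a function on $L$ with $|h||\nabla u|+|\nabla h||\nabla u|^2+|\nabla^2u|$ small, and let $\xi$ be the small tangent field solving $\xi-\frac12h_\xi\xi=\nabla u$. Then
$$\tilde x=x+J\xi,\qquad\tilde\vartheta=\vartheta+\tfrac12\la x,\xi\ra-u$$
is a Legendrian immersion $L^u$, with defect
\begin{equation}\label{N}
\begin{split}
\mathcal N(u)&=E+\arg\det(I-h_\xi+i\nabla\xi)-\tfrac12\la x,\xi\ra+u\\
&=E+(\Delta_f+1)u+Q(u),
\end{split}
\end{equation}
where $Q$ is at least quadratic in $(\nabla u,\nabla^2u)$.
\end{lemma}

\begin{proof}
For any tangent field $\xi$ we have $\la J\xi,d\xi\ra=h(\xi,\xi,\cdot)$, and therefore
$$\tilde x^*\beta=\tfrac12\la Jx-\xi,dx+Jd\xi\ra=x^*\beta+\tfrac12d\la x,\xi\ra-\la\xi-\tfrac12h_\xi\xi,\cdot\ra .$$
This equals $d\tilde\vartheta$. In an orthonormal tangent frame, viewed as a unitary basis of $\C^n$, the matrix of $d\tilde x$ is $I-h_\xi+i\nabla\xi$. The linear part of the argument of its determinant is $\operatorname{div}\xi$.
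\end{proof}

The same computation shows that every small Hamiltonian perturbation of a closed $L$ is, up to reparametrization, the projection of some $L^u$.

\section{The spectrum of an averaged self-shrinker}\label{sec3}

In this section we average Anciaux's self-shrinkers so as to obtain a Dirichlet form on $Y$ with at most $(n+1)^2$ eigenvalues in $[0,1]$.

Let $z(t)=re^{i\varphi}$ be a plane curve with $z'=e^{i(\varphi+\psi)}$. The Lagrangian $(t,e)\mapsto z(t)e$, $e\in S^{n-1}\subset\R^n$, has angle $n\varphi+\psi$. It is a self-shrinker if
\begin{equation}\label{ode}
r'=\cos\psi,\qquad r\varphi'=\sin\psi,\qquad\psi'=\Big(\frac r2-\frac nr\Big)\sin\psi .
\end{equation}
Put $\Psi=r^ne^{-r^2/4}$ and $c_*=\max\Psi=\Psi(\sqrt{2n})$. Then $c=\Psi\sin\psi$ is constant, and the weighted volume element is $r^{-1}\Psi\,dt\,de$. For $0<c<c_*$ the functions $r$ and $\psi\in(0,\pi)$ are periodic. The increment of $\varphi$ over a period is analytic in $c$, and it is not constant \cite{Anciaux}. So for a dense set of values of $c$ the curve closes up. We call the resulting immersions of $S^1\times S^{n-1}$ \emph{Anciaux self-shrinkers}.

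For $y=(x,\vartheta)$ with $x\ne0$, let $O_\psi(y)$ be the set of Lagrangian planes of angle $\vartheta$ mod $\pi$ which contain $e^{i\psi}x$. They have the form $\R e^{i\psi}x\oplus P_0$ with $P_0\subset(\C x)^\perp$, and make up one orbit of $SU(n-1)$. Let $\mathcal Z$ be the space of pairs $(y,P)$ with $P\in O_\psi(y)$ for some $\psi\in(0,\pi)$. The $G$-orbits in $\mathcal Z$ are the level sets of $(r,\psi)$.

Take the weighted volume of one period of \eqref{ode}, average it over $G$, and integrate against $\rho(c)\,dc$. The result is the $G$-invariant measure $\mu_\rho$ on $\mathcal Z$ with marginal
\begin{equation}\label{marginal}
r^{-1}\Psi^2\rho(\Psi\sin\psi)\,dr\,d\psi .
\end{equation}
We identify a plane with the orthogonal projection onto it. For a function $U$ on $Y\cap\{r>0\}$ put
$$\|U\|^2=\int U^2d\mu_\rho,\qquad\E(U)=\int|P\nabla_HU|^2d\mu_\rho ,$$
and let $H^1(\mu_\rho)$ be the space where both are finite.

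\begin{proposition}\label{cloud}
There is a smooth $\rho\geq0$ on $[0,c_*]$, positive for small $c>0$ and zero near $c_*$, such that $\mu=\mu_\rho$ is a probability measure with the following property. For some $\gamma,C>0$ and $\phi_1,\dots,\phi_{(n+1)^2}\in C_c(Y)$,
\begin{equation}\label{gap0}
(1+3\gamma)\|U\|^2\leq\E(U)+C\sum_i\la U,\phi_i\ra^2,\qquad U\in H^1(\mu).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: an explicit spectrum.} Let $a=\frac14$ if $n\geq3$, let $a=\frac12$ if $n=2$, and take $\rho=c^{1/a-2}$. Then $r$ has density proportional to $r^{-1}\Psi^{1/a}$. Given $y$, the mean of $\cos^2\psi$ is $a$ and that of $\sin\psi\cos\psi$ is zero. The mean of $P_0$ is half the identity of $(\C x)^\perp$. For $n\geq3$ this follows from $SU(n-1)$-invariance. For $n=2$ it holds because $P_0$ is $e^{-i\psi}$ times a fixed line and $\psi$ is uniform. So the mean of $P$ has the eigenvalues $a$, $1-a$, $\frac12$ on $\R x$, $\R Jx$, $(\C x)^\perp$.

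Expand $U$ in functions $u(r)h_{p,q}(x/r)e^{-im\vartheta}$, where $h_{p,q}$ is a spherical harmonic of bidegree $(p,q)$ and $m\in\frac{2\pi}T\Z$. Put $l=p-q$ and $\nu=2pq+(n-1)(p+q)$. The horizontal lift of $Jx/r$ has $\vartheta$-component $r/2$, and the sub-Laplacian of the unit sphere has eigenvalue $2\nu$ on $h_{p,q}$. Hence the operator of $\E$ acts on $u$ by
$$-au''-\Big(\frac{n-a}r-\frac r2\Big)u'+\Big[(1-a)\Big(\frac lr-\frac{mr}2\Big)^2+\frac\nu{r^2}\Big]u .$$
Define $\kappa\geq0$, $\Omega$ and $b$ by
$$a\kappa^2+(n-2a)\kappa=(1-a)l^2+\nu,\qquad\Omega=2ab+\tfrac12=\sqrt{\tfrac14+a(1-a)m^2}.$$
The functions $r^\kappa e^{-br^2/2}$ times Laguerre polynomials of degree $j\ge0$ in a multiple of $r^2$ form a complete system of eigenfunctions. No boundary condition arises at $r=0$, since the weight is $O(r^3)$. Substitution gives the eigenvalues
\begin{equation}\label{eigen}
\Lambda=nb+(\kappa+2j)\Omega-(1-a)lm .
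\end{equation}

If $m=0$, then $\Lambda=\kappa/2+j$. We have $\kappa=0,1,1,2$ for $(p,q)=(0,0)$, $(1,0)$, $(0,1)$, $(1,1)$. The eigenfunctions with $\Lambda\le1$ in these bidegrees span $\V$. For $(2,0)$ and $(0,2)$ we have $\kappa>2$ if $a=\frac14$, and $\kappa=2$ if $a=\frac12$. For $p+q\geq3$ we have $\kappa>2$.

Let $m\neq0$. If $n=2$, then $\kappa=p+q\ge|l|$ and $|m|\geq2$, so $\Lambda\geq2\Omega-1\geq\sqrt5-1>1$. If $n\geq3$, then $\nu\geq(n-1)|l|$ gives
$$(\kappa+2n-1)^2\geq3\big(|l|+\tfrac23(n-1)\big)^2+D^2,\qquad D^2=\tfrac13(8n^2-4n-1).$$
Since $\Omega^2=\frac3{16}m^2+\frac14$, the Cauchy--Schwarz inequality yields
$$\Lambda\geq(\kappa+2n)\Omega-n-\tfrac34|lm|\geq\Omega+\tfrac12(n-1)|m|+\tfrac12D-n .$$
For $n\geq4$ we have $D\geq n+2$, so $\Lambda\geq\frac{\sqrt7}4+\frac12>1$. For $n=3$ we have $|m|\geq2$, so $\Lambda\geq D/2>2$.

\emph{Step 2: the quadratics when $n=2$.} Let $B_\rho(U)=\E(U)-\|U\|^2$, computed with $\mu_\rho$. For $n=2$ the orthogonal complement of $\V$ in $H^1(\mu_1)$ is $Z\oplus Z'$. Here $Z$ consists of the real parts of holomorphic quadratic forms and lies in the kernel of $B_1$, and $B_1$ is coercive on $Z'$. The form $B_{c^2}$ is bounded on $H^1(\mu_1)$.

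If $h$ is a holomorphic quadratic form, then $|P_0\nabla h|$ does not depend on the line $P_0$. Under $\mu_{c^2}$ the means of $r^2$ and $r^4$ are $4$ and $20$. Thus $B_{c^2}(h)=2B_{c^2}(\operatorname{Re}h)$ is a positive multiple of the mean of $6r^2-r^4$, which is $4$. So $B_{c^2}$ is positive on $Z$, and $B_{1+\delta c^2}=B_1+\delta B_{c^2}$ is coercive on $Z\oplus Z'$ for small $\delta>0$. For $n=2$ we replace $\rho$ by $1+\delta c^2$.

\emph{Step 3.} In all dimensions, $\E(U)/\|U\|^2$ is now bounded below by a constant greater than $1$ under $(n+1)^2$ linear conditions which are continuous in $L^2$. Multiply $\rho$ by a cutoff which is $1$ on $[0,(1-\eta)c_*]$ and $0$ near $c_*$. This alters \eqref{marginal} only where $\sin\psi>1-\eta$. It therefore changes $\|U\|^2$ and $\E(U)$ by factors tending to $1$ as $\eta\to0$, uniformly in $U$. For small $\eta$ we obtain \eqref{gap0} with $\phi_i\in L^2$. After decreasing $\gamma$ we may approximate the $\phi_i$ by elements of $C_c(Y)$. Finally we normalize $\rho$.
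\end{proof}

\section{Coupling the rotations of finitely many self-shrinkers}\label{sec4}

In this section we pass from $\mu$ to the rotated copies of one closed, disconnected self-shrinker. A function may now take different values on different sheets through a point of $Y$. We recover the spectral gap by penalizing these differences.

For a closed Lagrangian self-shrinker $\Sigma$, possibly disconnected, give $X=G\times\Sigma$ the product of Haar measure and the normalized weighted volume. A point $(g,p)$ has a position $\pi(g,p)=g\hat p\in Y$ and a plane $gT_p\Sigma$. Functions on $Y$ are pulled back by $\pi$. We write $\|u\|=\|u\|_{L^2}$, $\E(u)=\|\nabla u\|^2$ and $\|u\|_{H^1}^2=\|u\|^2+\E(u)$, where $\nabla$ differentiates along $\Sigma$ only. The conditional expectation of $u$ with respect to $\pi$ is denoted by $\bar u$.

Fix $c_1<c_*$ with $\operatorname{supp}\rho\subset[0,c_1)$. Approximate $\rho\,dc$ weakly by finitely supported measures $\rho_j$ on $(0,c_1)$, with rational weights and with atoms at values of $c$ for which the curve closes up. Repeating components as needed, we obtain finite disjoint unions $\Sigma_j$ of Anciaux self-shrinkers such that the measure $\mu_j$ of $X_j=G\times\Sigma_j$ is mapped to a multiple of $\mu_{\rho_j}$.

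\begin{lemma}\label{compact}
Suppose $\|u_j\|_{H^1(X_j)}$ is bounded and $\|u_j-\bar u_j\|\to0$. Then there is $U\in H^1(\mu)$ such that, along a subsequence,
$$\|u_j\|\to\|U\|,\quad\|u_j\|_{L^1}\to\|U\|_{L^1},\quad\la u_j,\phi_i\ra\to\la U,\phi_i\ra,\quad\E(U)\leq\liminf\E(u_j).$$
\end{lemma}

\begin{proof}
\emph{Step 1: tightness.} Call a set $\{r\in I,\ |\cos\psi|\geq\eta\}$ \emph{good} if $I\subset(0,\infty)$ is a compact interval and $\eta>0$. On a self-shrinker, $\Delta_fr^2=2n-r^2$ and $\Delta_fr\geq\frac{n-1}r-\frac r2$. Multiplying by $u^2$ and integrating by parts, we get $\int(r^2+r^{-1})u^2d\mu_j\leq C\|u\|_{H^1}^2$.

Since $c\leq c_1$, \eqref{ode} shows that $|\psi'|$ is bounded above and away from zero where $r$ lies in a compact interval and $|\cos\psi|$ is small. The Sobolev inequality in $t$ then bounds the integral of $u^2$ over $\{r\in I,\ |\cos\psi|<\eta\}$ by $C_I\eta\|u\|_{H^1}^2$. So, uniformly in $j$, the integral of $u^2$ outside a large good set is an arbitrarily small multiple of $\|u\|_{H^1}^2$.

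On a good set $dt=dr/|\cos\psi|$, and the two branches of $\psi$ are smooth in $(r,c)$. So if $\phi(y,P)$ is smooth and supported in a good set, the density of $\pi_*(\phi\mu_{\rho_j})$ with respect to Lebesgue measure $dy$ converges smoothly to that of $\pi_*(\phi\mu)$. Tightness for $u=1$ shows that the mass of $\mu_{\rho_j}$ tends to $1$, so the same holds for $\pi_*(\phi\mu_j)$.

\emph{Step 2: compactness of $\bar u_j$.} Let $\chi(r)$ be a cutoff with compact support in $(0,\infty)$, and put $U_j=\chi\bar u_j$. This sequence is bounded in $L^2(dy)$. Let $\sigma(\psi)\geq0$ vanish near $\pi/2$ and equal $1$ near $0$ and $\pi$. Define matrices $B_j$ by $B_j\,dy=\pi_*(\sigma P\mu_j)$. On $\operatorname{supp}\chi$ they converge smoothly to a positive definite limit, because the planes with $\psi$ in any interval span $\C^n$.

Let $V_1,\dots,V_{2n}$ be the horizontal lifts of the coordinate fields. The field $Z_i=\sigma\chi PB_j^{-1}V_i$ is tangent to the sheets $\{g\}\times\Sigma_j$. It is supported in a good set and uniformly bounded in $C^1$ along the sheets. For a function $\zeta$ on $Y$,
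$$\int_YU_jV_i\zeta\,dy=\int\bar u_jZ_i\zeta\,d\mu_j=\int u_jZ_i\zeta\,d\mu_j-\int(u_j-\bar u_j)Z_i\zeta\,d\mu_j .$$
Integrate the first term on the right by parts along the sheets. With norms in $L^2(dy)$ for the rest of this step, we get
\begin{equation}\label{averaging}
\Big|\int_YU_jV_i\zeta\,dy\Big|\leq C\|\zeta\|+o(1)\|\nabla_H\zeta\| .
\end{equation}
Let $\Delta_H=\sum V_i^2$. We use the standard estimate $\|\partial_\vartheta\zeta\|+\|\nabla_H^2\zeta\|\leq C\|\Delta_H\zeta\|$, cf.\ \cite{FS}. On $Y$ it follows by Fourier series in $\vartheta$ and integration by parts, since the commutators $[V_i,V_k]$ are $0$ or $\pm\partial_\vartheta$.

Put $U_j^s=(1-s\Delta_H)^{-1}U_j$ for $s>0$. Then $\|\nabla_HU_j^s\|\leq Cs^{-1/2}$ and $\|\nabla_H^2U_j^s\|\leq Cs^{-1}$. Taking $\zeta=V_iU_j^s$ in \eqref{averaging} gives
$$\|U_j-U_j^s\|^2\leq\la U_j,U_j-U_j^s\ra=-s\la U_j,\Delta_HU_j^s\ra\leq Cs^{1/2}+o(1).$$
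For fixed $s$ the $U_j^s$ are bounded in the ordinary space $W^{1,2}_{loc}$. By Rellich's theorem and a diagonal argument, a subsequence of $\bar u_j$ converges in $L^2_{loc}(\{r>0\})$ to some $U$.

\emph{Step 3.} It follows that $u_j-U\to0$ in $L^2(\mu_j)$ on each good set. By Step 1, the integrals of $\phi u_j$, $\phi|u_j|$ and $\phi u_j^2$ converge to those of $\phi U$, $\phi|U|$ and $\phi U^2$ for every bounded continuous $\phi(y,P)$. This gives the first three assertions. For a smooth horizontal field $V$ with compact support in $\{r>0\}$, the self-shrinker equation gives
$$\Big|\int u_j\big(\operatorname{div}_PV-\tfrac12\la x,V\ra\big)d\mu_j\Big|=\Big|\int\la\nabla u_j,V\ra d\mu_j\Big|\leq\E(u_j)^{1/2}\|PV\| .$$
In the limit, the left side is the absolute value of the distributional pairing $\int\la P\nabla_HU,V\ra d\mu$. The matrix density of $\pi_*(P\mu)$ is smooth and positive definite, so the last assertion follows.
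\end{proof}

We can only penalize differences between sheets which can be joined by a neck. An ordered pair of Lagrangian planes is a \emph{Lawlor pair} if it is unitarily equivalent to
$$(\R^n,e^{i\alpha}\R^n),\qquad e^{i\alpha}=\operatorname{diag}(e^{i\alpha_1},\dots,e^{i\alpha_n}),\quad\alpha_k>0,\quad\sum\alpha_k=\pi .$$
Among pairs with equal Lagrangian angle this is an open condition, because the sum of the characteristic angles then lies in $\pi\Z$.

\begin{lemma}\label{partner}
Let $y=(x,\vartheta)$, $x\ne0$, and let $P\notin O_\psi(y)$ be a Lagrangian plane of angle $\vartheta$. Then there are $P',P''\in O_\psi(y)$ such that $(P,P')$ and $(P'',P)$ are Lawlor pairs.
\end{lemma}

\begin{proof}
For $n=2$ any two distinct planes of equal angle form a Lawlor pair. Let $n\geq3$. Choose unitary coordinates with $P=\R^n$ and write $e^{i\psi}x=v+iw$ with $v,w\in\R^n$, $w\neq0$. To find $P'$ it suffices to choose a real orthonormal basis in which $v+iw$ has at most two nonzero coordinates, with arguments mod $\pi$ that are positive and have sum less than $\pi$. We then complete these arguments to an admissible $\alpha$.

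If $v$ is a multiple of $w$, take $e_1=w/|w|$. Otherwise take an orthonormal basis $e_1,e_2$ of the span of $v,w$ with $e_1\perp w$. The first argument is then $0$ and the second lies in $(0,\pi)$. A slight rotation in the right direction makes the first one small and positive. Applying this to $v-iw$ and conjugating gives $P''$.
\end{proof}

From now on $\Sigma$ is a disjoint union of Anciaux self-shrinkers and possibly $\Sigma_*$. Call $p\in\Sigma$ \emph{regular} if $r(p)>0$ and either $dr(p)\neq0$ or $r$ is constant near $p$. By real analyticity almost every point is regular. A \emph{link} is a triple $(p,q,s)\in\Sigma\times\Sigma\times G$ such that $s\hat q=\hat p$ and $(T_p\Sigma,sT_q\Sigma)$ is a Lawlor pair.

A \emph{coupling} is a probability measure $\nu$ on a compact set of links with the following properties. The points $p,q$ are regular, $q$ lies on an Anciaux component, and the laws of $p$ and $q$ give mass $O(\varrho^{n-1})$ to balls of radius $\varrho$. Its penalty is
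$$\cS(u)=\int\!\!\int_G|u(g,p)-u(gs,q)|^2\,dg\,d\nu .$$
By the trace inequality (see \eqref{schur} below), this is a bounded form on $H^1(X)$.

\begin{lemma}\label{fibre}
Let $\Sigma$ be a finite disjoint union of Anciaux self-shrinkers and $\delta>0$. There are a coupling and a constant $\kappa$ with $\|u-\bar u\|^2\leq\kappa\cS(u)+\delta\|u\|_{H^1}^2$ for all $u$.
\end{lemma}

\begin{proof}
Let $I$ be the range of $r$ with a small neighbourhood of its finitely many critical values removed. By the Sobolev inequality on $\Sigma$, the set $\{r\notin I\}$ contributes at most $\delta\|u\|^2_{H^1}$. Over $\{r\in I\}$ the map $\pi$ is a bundle with compact fibres $X_y$ and smooth positive conditional measures $\mu_y$. The planes of the points of $X_y$ fill finitely many orbits $O_\psi(y)$. There are at least two, since $\psi$ and $\pi-\psi$ occur together.

Call two of these planes adjacent if they form a Lawlor pair in some order. Adjacency is open, and by Lemma \ref{partner} each plane is adjacent to a plane in every other orbit. The classes of the equivalence relation generated by adjacency are therefore open. As the orbits are connected, there is only one class.

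By compactness, $X_y$ is covered by finitely many open sets, indexed by the vertices of a connected graph, such that points of neighbouring sets have adjacent planes. Comparing mean values along the graph, we bound the variance of $u$ on $X_y$ by a constant times the integral of $|u(\xi)-u(\xi')|^2\,d\mu_y\,d\mu_y$ over a compact set of Lawlor pairs. The same sets work for nearby $y$.

Hence one constant and one compact $G$-invariant set of Lawlor pairs work for all $y$ over $I$. Restrict the measure $\int\mu_y\otimes\mu_y$ on pairs $((g,p),(g',q))$ to that set and normalize it. By invariance, $g$ is Haar distributed and independent of $(p,q,g^{-1}g')$. The law of this triple is the required coupling. The laws of $p$ and $q$ have bounded densities.
\end{proof}

\begin{proposition}\label{coupled}
For each $\delta>0$ there are a closed self-shrinker $\Sigma$ having $\Sigma_*$ as a component, a coupling and a constant $C$ such that for all $u\in H^1(G\times\Sigma)$
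\begin{align}
(1+2\gamma)\|u\|^2&\leq\E(u)+C\cS(u)+C\sum_i\la u,\phi_i\ra^2,\label{gap1}\\
\|u\|^2&\leq\delta\E(u)+C\cS(u)+C\|u\|_{L^1}^2 .\label{super1}
\end{align}
\end{proposition}

\begin{proof}
The ranges of $r$ on the $\Sigma_j$ exhaust $(0,\infty)$. Choose compact sets $K_j\subset\Sigma_*$ of regular points, with $r(K_j)$ in the interior of that range and $\operatorname{Vol}(\Sigma_*\setminus K_j)\to0$. For $p\in K_j$, two distinct values of $\psi$ occur at regular points of $\Sigma_j$ of radius $r(p)$. Lemma \ref{partner} therefore gives a link $(p,q,s)$ with $q\in\Sigma_j$ regular. By openness we can choose it measurably within a compact set of such links.

Let $p$ be distributed by weighted volume on $K_j$, and replace $(q,s)$ by $(kq,sk^{-1})$ with $k\in SO(n)$ uniform. This defines a coupling with penalty $\cS_j^*$. With the probability measure of each space, the Sobolev and trace inequalities give
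$$\|u\|^2_{L^2(G\times\Sigma_*)}\leq o(1)\|u\|^2_{H^1(G\times\Sigma_*)}+2\cS_j^*(u)+C_j\|u\|^2_{H^1(X_j)} .$$
The constant $C_j$ does not change if we replace $\Sigma_j$ by several copies of itself and spread $q$ evenly over them. Take so many copies that the share of $\Sigma_*$ in the weighted volume of $\Sigma_*\sqcup\Sigma_j$ is $o(1/(1+C_j))$. Then apply Lemma \ref{fibre} to the new $\Sigma_j$ with $\delta=1/j$, and average the two couplings. In the measure of $G\times(\Sigma_*\sqcup\Sigma_j)$ we obtain, for some $\kappa_j\ge1$,
$$\|u\|^2_{L^2(G\times\Sigma_*)}+\|u-\bar u\|^2_{L^2(X_j)}\leq\kappa_j\cS_j(u)+o(1)\|u\|^2_{H^1}.$$

We claim that $\Sigma=\Sigma_*\sqcup\Sigma_j$ and $C=j\kappa_j$ work for large $j$. Otherwise one of the two inequalities fails along a subsequence, for functions with $\|u_j\|=1$. Then $\E(u_j)$ is bounded and $\kappa_j\cS_j(u_j)\to0$. Lemma \ref{compact} gives a limit with $\|U\|=1$. If \eqref{gap1} fails, then $\E(U)\leq1+2\gamma$ and $U\perp\phi_i$, contradicting \eqref{gap0}. If \eqref{super1} fails, then $\|U\|_{L^1}=0$, which is absurd.
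\end{proof}

\section{Gluing along a random graph}\label{sec5}

In this section we realize the penalty by necks. The outcome is an approximate self-shrinker on which \eqref{gap1} and \eqref{super1} hold without $\cS$.

Put $m=400n^3$, and fix $\Sigma$ and $\nu$ from Proposition \ref{coupled} with $\delta=\frac1{4m}$. Constants may depend on these data, but not on the parameter $\eps\to0$. Put
$$\ell=|\log\eps|,\qquad R=\eps^{-1/(10n)},\qquad K=R^{1/(10n)},\qquad k=\lceil\ell^3\eps^{2-n}\rceil .$$
We write $A\lesssim B$ for $A\leq C\ell^CB$.

Give $G$ a bi-invariant metric. For every large $M$ it has a partition into $M$ sets of equal measure and diameter $O(M^{-1/\dim G})$ \cite{GL}. Choose such a partition $G_1,\dots,G_M$ with diameters at most $\eps^3$ and $M$ comparable to $\eps^{-3n^2}$, and points $g_i\in G_i$. The \emph{sheets} are the self-shrinkers $g_i\Sigma$. We regard a function $u=(u_i)$ on their disjoint union as the function on $G\times\Sigma$ equal to $u_i$ for $g\in G_i$.

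\subsection{Lawlor necks}
The Legendrian graph over $\R^n$ with potential $v$ is
$$X\mapsto(X+i\nabla v,\ \tfrac12X\cdot\nabla v-v).$$
Let $\Phi(X)=\Phi(|X|)$ be $\log|X|$ if $n=2$ and $-|X|^{2-n}/(n-2)$ if $n\geq3$.

We recall Lawlor's construction \cite{Lawlor,Joyce}. For $a_1,\dots,a_n>0$ with $\prod a_j=n^{-2}$, put
$$\Pi(t)=\frac{\prod(1+a_jt^2)-1}{t^2},\qquad\alpha_j(t)=\int_{-\infty}^t\frac{a_j\,d\tau}{(1+a_j\tau^2)\sqrt{\Pi(\tau)}} .$$
The points with coordinates $e^{i\alpha_j(t)}(a_j^{-1}+t^2)^{1/2}e_j$, where $t\in\R$ and $e\in S^{n-1}$, form an exact Lagrangian of constant angle $0$ mod $\pi$. It is asymptotic to $\R^n$ and $e^{i\alpha}\R^n$, where $\alpha=\alpha(\infty)$. The map $a\mapsto\alpha$ is a homeomorphism onto $\{\alpha_j>0,\ \sum\alpha_j=\pi\}$.

As $t\to-\infty$ we have $\alpha_j(t)=\alpha_j(\infty)-\alpha_j(-t)=|t|^{-n}(1+O(t^{-2}))$. Hence the neck has a Legendrian lift whose two ends have the potentials
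\begin{equation}\label{ends}
\begin{aligned}
&\Phi(X)-\Phi(R^2)+O(|X|^{-n}),\\
-&\Phi(X)+\Phi(R^2)-h_\alpha+O(|X|^{-n}),
\end{aligned}
\end{equation}
with corresponding bounds on derivatives. The constant in the first line is our choice of lift, and it determines $h_\alpha=2\Phi(R^2)+O(1)=O(\ell)$. All $\alpha$ below lie in a fixed compact set.

\subsection{The choice of necks}
For $q\in\Sigma$ with $r(q)>0$, let $\Xi_q\in\mathfrak u(n)$ be $\frac i{n-1}$ times the projection onto $(\C x(q))^\perp$. Then $\exp(h\Xi_q)$ raises the $\vartheta$-coordinate of $\hat q$ by $h$. Given a link $(p,q,s)$ with angles $\alpha$, and $t\in[1,2]$, put
$$s_t=s\exp(t\eps^2h_\alpha\Xi_q).$$
The matrix $D_{ij}=M|G_is_t\cap G_j|$ is doubly stochastic. By Birkhoff's theorem there is a random permutation $\sigma$ with $\mathbb P(\sigma(i)=j)=D_{ij}$. It satisfies
\begin{equation}\label{match}
d(g_{\sigma(i)},g_is_t)\leq2\eps^3\qquad\text{for all }i .
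\end{equation}
A \emph{layer} consists of a link of law $\nu$, an independent uniform $t\in[1,2]$, and such a permutation. It will join $g_ip$ to $g_{\sigma(i)}q$, for every $i$, by a neck of size $\eps\sqrt t$.

Fix an $\eps$-net of $O(\eps^{-n})$ points in $\Sigma$. Let $[v]_p$ be the mean of $v$ over the annulus of radii $4R\eps$ and $5R\eps$ about a net point nearest to $p$. To a layer we associate the form
$$S(u)=\frac1M\sum_i\big|[u_i]_p-[u_{\sigma(i)}]_q\big|^2 .$$

Let $\Gamma$ be the Green function of $1-\Delta_f$ on $\Sigma$. It satisfies $|\nabla^j\Gamma|\leq Cd^{2-n-j}$, with an extra factor $1+|\log d|$ when $n=2$ and $j=0$. We place different components of $\Sigma$ at a fixed large distance. For any measure $\omega\geq0$ on $\Sigma$, Schur's test gives
\begin{equation}\label{schur}
\int v^2d\omega\leq C\Big(\sup_x\int\Gamma(x,y)\,d\omega(y)\Big)\|v\|^2_{H^1(\Sigma)} .
\end{equation}

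\begin{lemma}\label{layers}
For small $\eps$ there is a family of between $k/2$ and $k$ layers, with points $p_l,q_l$ and forms $S_l$, such that:
\begin{itemize}
\item[(1)] the points $p_l,q_l$ are at mutual distance at least $10R^3\eps$;
\item[(2)] $\sum_z\eps^{n-2}(\eps+d(x,z))^{2-n}\leq C\ell^3$ for all $x$, where $z$ runs over these points;
\item[(3)] $\cS(u)\leq\frac Ck\sum_lS_l(u)+o(1)\|u\|_{H^1}^2$ for all functions $u$ on the sheets.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: the mean of $S$.} Its expectation over $\sigma$ is
$$\int_G\big|[u(g,\cdot)]_p-[u(gs_t,\cdot)]_q\big|^2dg .$$
For $a,b\in\C$ and $\xi\in\R$ we have
$$|a-b|^2\leq C\int_1^2|a-e^{it\xi}b|^2dt .$$
Indeed, the integral is at least the variance of $e^{it\xi}b$, hence at least $c|b|^2\min(1,\xi^2)$, and this controls $|b-e^{it\xi}b|^2$. Apply the spectral theorem to the right translations by $\exp(h\Xi_q)$ on $L^2(G)$. We find that the mean over $t$ controls the same expression with $s$ in place of $s_t$.

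The growth condition on the laws of $p$ and $q$, and the trace inequality on balls of radius $CR\eps$, give $\int|v(p)-[v]_p|^2d\nu\leq CR\eps\|\nabla v\|^2$, and likewise for $q$. Therefore
\begin{equation}\label{mean}
\cS(u)\leq C\,\mathbb ES(u)+o(1)\|u\|_{H^1}^2,\qquad\mathbb ES(u)\leq C\|u\|_{H^1}^2 .
\end{equation}

\emph{Step 2: concentration.} Sample $k$ independent layers. The $S_l$ are nonnegative operators on a fixed subspace of $H^1$ of dimension $N\leq CM\eps^{-n}$. By \eqref{schur} their norms are at most $B=C\ell\eps^{2-n}$, and their mean has bounded norm. The matrix Bernstein inequality \cite[Theorem 1.4]{Tropp} gives, for $0<\eta\le1$,
$$\mathbb P\Big(\Big\|\frac1k\sum S_l-\mathbb ES\Big\|\geq\eta\Big)\leq2Ne^{-ck\eta^2/B}.$$
For $\eta=\ell^{-1/4}$ this tends to zero. So with probability $1-o(1)$ the full sample satisfies (3).

Chernoff's bound, applied to polynomially many balls, shows the following with probability $1-o(1)$: every ball of radius $\varrho\geq\eps$ contains at most $C(k\varrho^{n-1}+\ell)$ sampled points. Summing over dyadic annuli, we get for any set $D$ of sampled points and any $\varrho\geq\eps$
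\begin{equation}\label{potential}
\sum_{z\in D}(\eps+d(x,z))^{2-n}\leq C\big(k\varrho+\ell\eps^{2-n}+\varrho^{2-n}\#D\big).
\end{equation}
With $\varrho=1$ this proves (2).

\emph{Step 3: deletion.} In each layer $d(p,q)\geq c$, since two planes in one orbit $O_\psi(y)$ are never transverse. Delete every layer with a point within $10R^3\eps$ of a point of another layer. The expected fraction deleted is $O(k(R^3\eps)^{n-1})=o(\eps^{1/2})$. So with probability $1-o(1)$ at most $\eps^{1/2}k$ layers are deleted.

Let $D$ be the set of their points. By \eqref{schur}, and \eqref{potential} with $\varrho=\eps^{1/(2n)}$, their contribution to $\frac1k\sum S_l(u)$ is at most
$$\frac2{kM}\sum_i\sum_{z\in D}[u_i]_z^2\leq C\ell\big(\eps^{1/(2n)}+\ell^{-2}\big)\|u\|_{H^1}^2=o(1)\|u\|_{H^1}^2 .$$
The remaining layers therefore satisfy (1)--(3).
\end{proof}

\subsection{The approximate self-shrinker}
Each neck will be paired with an opposite one, so that their leading terms cancel at larger distances.

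Consider one layer and put $e=\eps\sqrt t$. At a point $(x_0,\vartheta_0)$ of a sheet with tangent plane $U\R^n$ we use the chart
$$(X,\Theta)\mapsto\big(x_0+eUX,\ \vartheta_0+\tfrac e2\la Jx_0,UX\ra+e^2\Theta\big),$$
which multiplies the contact form by $e^2$. In this chart the sheet has a potential of size $O(\eps R^9)$ in $C^5(B_{3R^3})$. We call a term \emph{negligible} if it is $O(R^{-4n})$ in $C^5$. This potential is negligible, and so is the variation of $\vartheta$ over the regions considered below.

Since $p$ is regular, there is $p'$ with $r(p')=r(p)$ whose coordinate $X'$ in the chart at $p$ has $|X'|=R^2$. Choose $q'$ near $q$ in the same way. By Lemma \ref{partner} and openness there is a link $(q',p',s')$, with angles in a fixed compact set. Choose any permutation $\sigma'$ satisfying \eqref{match} for this link and the same $t$. We call $p,p',q,q'$ the \emph{sites} of the layer.

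Let $\chi$ be $1$ on $B_1$ and $0$ outside $B_2$. On every sheet, in the chart at $p$, add to the potential the function
\begin{equation}\label{dipole}
\chi(X/R^3)\big(\Phi(X)-\Phi(X-X')\big).
\end{equation}
In the chart at $q$ subtract the corresponding function. By Lemma \ref{layers}(1) the modified regions are disjoint.

Up to a real rotation and negligible terms, the chart at $p'$ is the translate by $X'$ of the chart at $p$. Hence in the chart at any site, the new potential on $R\leq|X|\leq2R$ is
\begin{equation}\label{near}
\pm\big(\Phi(X)-\Phi(R^2)\big)+w,\qquad|\nabla^jw|\leq CR^{1-n-j}\quad(j\leq5).
\end{equation}
The sign is $+$ at $p,q'$ and $-$ at $q,p'$.

Place the lifted neck \eqref{ends} in the chart at $g_i\hat p$, with $U$ adapted to the Lawlor pair. By \eqref{match}, the point $g_{\sigma(i)}\hat q$ has coordinates $(0,h_\alpha)+O(\eps)$ in this chart. The tangent plane of its sheet there is within $O(\eps^2\ell)$ of $e^{i\alpha}\R^n$. So the first end of the neck has the form \eqref{near} in the chart at $g_i\hat p$, and the second end has the form \eqref{near} in the chart at $g_{\sigma(i)}\hat q$.

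Remove $|X|<R$ from both sheets, insert the neck, and interpolate the potentials on $R\leq|X|\leq2R$. Join $g_i\hat q'$ to $g_{\sigma'(i)}\hat p'$ in the same way. Doing this for all $i$ and all layers gives a closed Legendrian $L_0$. Its second fundamental form satisfies $|\nabla^jh|\leq C\eps^{-1-j}$ for $j\le2$.

Let $\varrho$ be the distance to the nearest site of the sheet, and on a neck the distance to its centre. We identify $L_0\cap\{\varrho\geq K\eps\}$ with part of the sheets by normal projection. The two metrics agree outside the modified regions, and differ inside them by $O((\eps/\varrho)^n)$ in $C^2$ at scale $\eps$. From now on a \emph{neck} includes both ends up to $\varrho=6R\eps$.

On $\Sigma$, and so on each sheet, define the weight
$$W(x)=1+\sum_{\text{sites }z}\eps^{n-2}(\eps+d(x,z))^{-n}.$$
By Lemma \ref{layers}(1), the sites other than the nearest two contribute $O(\eps^{-2}R^{-3n}\ell)$. So $W\leq C\eps^{-2}$, and $W$ is comparable to $\eps^{n-2}(\eps+\varrho)^{-n}$ for $\varrho\leq6R\eps$. We use the latter expression to extend $W$ to $L_0\cap\{\varrho<K\eps\}$. Note also that Lemma \ref{layers}(2) remains true when $z$ runs over all sites.

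\begin{lemma}\label{error}
The defect of $L_0$ satisfies $|E|+\eps|\nabla E|\leq C\eps^2R^{-1}W$.
\end{lemma}

\begin{proof}
Outside the modified regions $E=0$. Inside them $\eps^2R^{-1}W\geq cR^{-1-3n}$, so negligible terms are harmless. On an unmodified Lawlor neck $\theta$ is constant and $E$ is negligible. On a graph with potential $v$ we have $E=\Delta v+O(|\nabla^2v|^2)$ up to negligible terms. Here $|\nabla^2v|\leq C(\eps/\varrho)^n$ and $\varrho\geq cR\eps$, so the quadratic term is acceptable.

Since $\Phi$ is harmonic, $\Delta v$ is negligible except on the cutoff annuli. At $|X|\sim R$ it is $O(R^{-1-n})$ by \eqref{near}. At $|X|\sim R^3$ the function \eqref{dipole} is $O(R^2|X|^{1-n})$, so $\Delta v=O(R^{-1-3n})$. The first derivatives in the chart obey the same bounds.
\end{proof}

We need the elementary convolution estimate on $\Sigma$
\begin{equation}\label{conv}
\int(\eps+d(x,y))^{2-n-j}(\eps+d(y,z))^{-n}dy\leq C\ell\,(\eps+d(x,z))^{2-n-j},\quad j=0,1,2 .
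\end{equation}
It follows by treating separately the points $y$ within $\frac12d(x,z)$ of $x$, those within that distance of $z$, and the rest. Together with Lemma \ref{layers}(2) it gives $\int\Gamma(x,y)W(y)\,dy\lesssim1$.

We give $L_0$ the weighted volume divided by $M\int_\Sigma e^{-f}$. Its total mass tends to $1$.

\begin{proposition}\label{glued}
For small $\eps$ and all $u\in H^1(L_0)$,
\begin{align}
\int Wu^2&\lesssim\|u\|_{H^1}^2,\label{hardy}\\
(1+\gamma)\|u\|^2&\leq\|\nabla u\|^2+C\sum_i\la u,\phi_i\ra^2,\label{gap2}\\
\|u\|^2&\leq\frac1{2m}\|\nabla u\|^2+C\|u\|_{L^1}^2 .\label{super2}
\end{align}
\end{proposition}

\begin{proof}
Cut a neck $N$ into a core of size $\eps$ and $O(\ell)$ dyadic annuli. Apply the Poincar\'e inequality on consecutive pieces and add up with the Cauchy--Schwarz inequality. For each piece $A$ and either site $z$ of $N$ we obtain, with unnormalized volumes,
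\begin{equation}\label{chain}
\frac1{|A|}\int_A|u-[u]_z|^2\leq C\ell\eps^{2-n}\int_N|\nabla u|^2 .
\end{equation}

We transplant $u$ to a function $\tilde u$ on the sheets. At each end of $N$ there are at least $c\ell$ dyadic annuli with $R^{1/2}\eps\leq\varrho\leq R\eps$. One of them carries at most $C/\ell$ times the energy of $u$ on $N$. Keep $u$ outside this annulus, interpolate across it to the mean value over it, and continue by that constant inside. Then
$$\E(\tilde u)\leq(1+o(1))\|\nabla u\|^2,\qquad\|\tilde u\|\leq C\|u\|,\qquad[\tilde u]_z=[u]_z .$$

By \eqref{schur}, inequality \eqref{hardy} holds for $\tilde u$ on the sheets. Each piece $A$ has $\int_AW$ comparable to $\eps^{n-2}$, so \eqref{chain} gives
$$\int_NWu^2\leq C\ell^2\int_N|\nabla u|^2+C\ell\eps^{n-2}[u]_z^2 .$$
The last term is at most $C\ell$ times the integral of $W\tilde u^2$ over the annulus defining $[u]_z$. This proves \eqref{hardy}.

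On the modified regions $W\geq\eps^{-1}$. So the $L^2$ norms of $u$ and $\tilde u$ there are $o(1)\|u\|_{H^1}$. Consequently the $L^2$ norms, the $L^1$ norms and the products with $\phi_i$ of $u$ and $\tilde u$ differ by $o(1)\|u\|_{H^1}$. Finally, \eqref{chain} and the disjointness of the necks give
$$\frac1k\sum_lS_l(\tilde u)\leq\frac{C\ell\eps^{2-n}}k\|\nabla u\|^2\leq C\ell^{-2}\|\nabla u\|^2 .$$
By Lemma \ref{layers}(3), $\cS(\tilde u)=o(1)\|u\|^2_{H^1}$. Now apply \eqref{gap1} and \eqref{super1} to $\tilde u$ and absorb the errors.
\end{proof}

\section{Construction of the stable self-shrinkers}\label{sec6}

In this section we invert $\Delta_f+1$ on $L_0$ modulo the functions $q_A$, solve the nonlinear equation, and prove Theorems \ref{thm1} and \ref{thm2}.

Let $|F|_x$ be the scale-invariant $C^{0,1/2}$ norm of $F$ on the intrinsic ball $B_\eps(x)$. Put
$$\|F\|_*=\sup_x\frac{|F|_x}{W(x)},\qquad\|u\|_{**}=\sup_x\Big(|u|+\frac{|\nabla u|}{W^{1/2}}+\frac{|\nabla^2u|_x}{W}\Big).$$

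\begin{proposition}\label{linear}
For small $\eps$ there is a linear map $F\mapsto(u,A)$ with
$$(\Delta_f+1)u=F+q_A\ \text{ on }L_0,\qquad\|u\|_{**}\leq R^{1/4}\|F\|_* .$$
\end{proposition}

\begin{proof}
\emph{Step 1: $L^2$.} By Lemma \ref{error} and \eqref{hardy}, $\|\nabla E\|^2\leq CR^{-2}\int W\to0$. So by \eqref{almosteigen} the functions \eqref{V} solve their eigenvalue equations up to $o(1)$ in $L^2$. Their Gram matrix converges to the one on $G\times\Sigma$. That matrix is positive definite, since the rotations of $\Sigma$ cover an open subset of $\C^n$.

By \eqref{gap2} there are at most $(n+1)^2$ eigenvalues below $1+\gamma$. Hence there are exactly that many, of which $1$, $2n$ and $n^2$ tend to $0$, $\frac12$ and $1$ respectively. Let $\Pi_1$ be the spectral projection for the last group. Then $A\mapsto\Pi_1q_A$ is an isomorphism onto the range of $\Pi_1$, with uniformly bounded inverse.

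Let $\|F\|_*\leq1$. By \eqref{hardy}, $|\la F,v\ra|\lesssim\|v\|_{H^1}$. Choose $A$ with $\Pi_1(F+q_A)=0$, and let $u$ be the solution with $\Pi_1u=0$. Then $|A|+\|u\|\lesssim1$, and so $\|F+q_A\|_*\lesssim1$.

\emph{Step 2: $L^m$ and $L^\infty$.} Put $v=|u|^{m/2}$ and test the equation with $|u|^{m-2}u$. By H\"older's inequality and \eqref{hardy},
$$\|\nabla v\|^2\leq m\|v\|^2+C\ell^C\int W|u|^{m-1}\leq m\|v\|^2+C\ell^{C}\|v\|_{H^1}^{2-2/m}.$$
Inequality \eqref{super2} lets us absorb the term $m\|v\|^2$. We obtain
$$\|u\|_{L^m}\leq\|v\|_{H^1}^{2/m}\leq C\|u\|_{L^{m/2}}+C\ell^C .$$
Interpolating $L^{m/2}$ between $L^2$ and $L^m$ gives $\|u\|_{L^m}\lesssim1$. A ball of radius $\eps$ has measure at least $c\eps^n/M\geq c\eps^{4n^2}$. The local elliptic estimate at scale $\eps$ and the bound $\eps^2W\leq C$ now give
$$\|u\|_{L^\infty}\lesssim\eps^{-4n^2/m}=R^{1/10}.$$

\emph{Step 3: derivatives.} The Schauder estimate at scale $\eps$ gives $\eps|\nabla u|+\eps^2|\nabla^2u|_x\lesssim R^{1/10}$. On $\varrho\leq4K\eps$ we have $\eps^2W\geq cK^{-n}=cR^{-1/10}$. So this region contributes $\lesssim R^{1/5}$ to $\|u\|_{**}$.

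On $\Sigma$ itself we claim that
\begin{equation}\label{sheet}
\|v\|_{**}\lesssim\|(1-\Delta_f)v\|_* .
\end{equation}
Represent $v$ by $\Gamma$, and normalize the right side to $1$. The part of the source within $3\eps$ of $x$ is handled by the Schauder estimate at scale $\eps$. By \eqref{conv}, the rest contributes
$$\lesssim1+\sum_z\eps^{n-2}(\eps+d(x,z))^{2-n-j}$$
to $|\nabla^jv|_x$. For $j=0$ this is $\lesssim1$ by Lemma \ref{layers}(2), and for $j=2$ it is $W$. For $j=1$ it is $\lesssim W^{1/2}$ by the Cauchy--Schwarz inequality. This proves \eqref{sheet}.

Apply \eqref{sheet} on each sheet to $\chi u$, where $\chi=0$ for $\varrho\leq K\eps$ and $\chi=1$ for $\varrho\geq2K\eps$. The terms containing derivatives of $\chi$ have $\|\cdot\|_*\lesssim R^{1/5}$. The operators $\Delta_f$ of $L_0$ and of the sheet differ by second order coefficients $O((\eps/\varrho)^n)$ and first order coefficients $O(\eps^{-1}(\eps/\varrho)^n)$. On the support of $\chi$ these are $O(K^{-1})$ and $O(K^{-1}W^{1/2})$ respectively. Altogether
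$$\|u\|_{**}\lesssim R^{1/5}+K^{-1}\|u\|_{**},$$
and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
The leading terms of $Q(u)$ in \eqref{N} are bounded by a constant times
$$\big(|h||\nabla u|+|\nabla^2u|\big)^2+\big(|h|+|\nabla h|\big)|\nabla u|^2 .$$
After rescaling by $\eps^{-1}$, $Q$ is a smooth function of the first two derivatives of $\eps^{-2}u$ with bounded coefficients, and it vanishes to second order. Since $W\leq C\eps^{-2}$, we get
$$\|Q(u)-Q(v)\|_*\leq C\eps^{-2}\big(\|u\|_{**}+\|v\|_{**}\big)\|u-v\|_{**}$$
whenever $\|u\|_{**},\|v\|_{**}\leq c\eps^2$. By Lemma \ref{error}, $\|E\|_*\leq C\eps^2R^{-1}$.

Send $u$ to the solution given by Proposition \ref{linear} for $F=-E-Q(u)$. This map takes the ball $\|u\|_{**}\leq\eps^2R^{-1/2}$ into itself, with Lipschitz constant $O(R^{-1/4})$. Its fixed point solves $\mathcal N(u)=q_A$, and is smooth by elliptic regularity. Let $L=L_0^u$. Its position vector differs from that of $L_0$ by $o(1)$ in $C^1$. So the metrics and weighted volumes agree up to factors $1+o(1)$.

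The defect of $L$ is $q_A$ evaluated on $L_0$. Its gradient differs from that of $q_A$ evaluated on $L$ by $o(1)|A|$. Hence \eqref{balance} on $L$ gives $\|\nabla q_A\|^2=o(1)|A|^2$. On the other hand, Step 1 above gives $\|\nabla q_A\|^2=\|q_A\|^2+o(1)|A|^2\geq c|A|^2$. Therefore $A=0$ for small $\eps$, and $L$ is a self-shrinker.

By \eqref{gap2} and the min-max principle, $L$ has at most $(n+1)^2$ eigenvalues below $1+\gamma/2$. The space $\V$ restricts injectively to $L$ and supplies that many eigenfunctions. So $L$ is strictly Hamiltonian F-stable. In particular the eigenvalue $0$ is simple, and $L$ is connected. It is orientable if $T=2\pi$.

We have $\lambda(L)\geq F_{0,1}(L)\geq cM$. The manifold $L$ is made from $O(M)$ connected manifolds by attaching at least $kM$ necks, so $b_1(L)\geq kM-CM$. Both tend to infinity as $\eps\to0$. Finally, replace $L$ by $g_1^{-1}L$. The unmodified part of the component $\Sigma_*$ of the first sheet is the domain required in Theorem \ref{thm2}. Its complement has volume $O(k(R^3\eps)^n)=o(1)$.
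\end{proof}

\section{Stability under the Lagrangian mean curvature flow}\label{sec7}

In this section we write the rescaled flow as an equation for the potential and deduce Theorem \ref{thm3} from the spectral gap.

\begin{proof}[Proof of Theorem \ref{thm3}]
Lift $L$ to $Y$ with $T=\pi$. Along a family $L^{u(\tau)}$, the formulas of Lemma \ref{deform} show that the contact form takes the value $-\partial_\tau u$ on the velocity. So the normal velocity in $\C^n$ is $J\nabla\partial_\tau u$. By \eqref{defect}, solutions of
\begin{equation}\label{flow}
\partial_\tau u=\mathcal N(u)=(\Delta_f+1)u+Q(u)
\end{equation}
move with normal velocity $H+\frac12x^\perp$. That is, $e^{-\tau/2}L^{u(\tau)}$ is a mean curvature flow in the time $t=1-e^{-\tau}$. Equation \eqref{flow} is strictly parabolic for small $u$.

Let $\mathcal G$ be the group generated by $G$ and the maps $(x,\vartheta)\mapsto(x+w,\vartheta+b+\frac12\la Jw,x\ra)$. The potentials of its infinitesimal generators are exactly the elements of $\V$. By the implicit function theorem, a small $L^u$ can be moved by some $g\in\mathcal G$ so that its potential becomes orthogonal to $\V$. The distance of $g$ from the identity is bounded by a constant times the norm of the projection of $u$ to $\V$. So after a rigid motion, $L'=L^{u_0}$ with $u_0\perp\V$ small.

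Let $\|\cdot\|$ now be the $C^{4,1/2}$ norm. By strict stability we can fix $\tau_0$ such that $e^{\tau_0(\Delta_f+1)}$ has norm at most $\frac14$ on $\V^\perp$. By standard parabolic theory, the solution of \eqref{flow} with small initial value $u_0$ exists up to time $2\tau_0$, and
$$u(\tau_0)=e^{\tau_0(\Delta_f+1)}u_0+O(\|u_0\|^2).$$
On $[\tau_0,2\tau_0]$ all its $C^j$ norms are $O(\|u_0\|)$. The projection of $u(\tau_0)$ to $\V$ is $O(\|u_0\|^2)$. Moving by an element of $\mathcal G$ of that size gives a potential $u_1\perp\V$ with $\|u_1\|\leq\frac12\|u_0\|$.

The mean curvature flow commutes with rigid motions and parabolic rescalings, so we can iterate. At the times $t_j=1-e^{-j\tau_0}$ we obtain $L'_{t_j}=x_j+e^{-j\tau_0/2}U_jL^{u_j}$, with
$$\|u_j\|\leq2^{-j}\|u_0\|,\qquad|U_{j+1}-U_j|+e^{j\tau_0/2}|x_{j+1}-x_j|\leq C4^{-j}.$$
Hence $U_j\to U$ and $x_j\to x_\infty$, with $e^{j\tau_0/2}|x_j-x_\infty|\to0$. This gives the asserted smooth convergence, with centre $x_\infty$.

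The entropy of a closed self-shrinker is $F_{0,1}$. This is \cite[Lemma 7.10]{CM}, whose proof works in any codimension. By Huisken's monotonicity formula,
$$\lambda(L')\geq F_{x_\infty,1}(L')\geq F_{0,1}(UL)=\lambda(L).$$
If equality holds, the rescaled flow is stationary, and so $L'=x_\infty+UL$.
\end{proof}

\end{document}
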